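\documentclass[11pt, a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}

\begin{document}

\title{The characterization of multi-component (2+1)-dimensional integrable systems of hydrodynamic type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $(2+1)$-dimensional systems of hydrodynamic type with any number $m$ of components and an irreducible dispersion relation. We prove that such a system is integrable by hydrodynamic reductions if and only if it has a scalar pseudopotential. Ferapontov and Khusnutdinova established this for $m=2$ and conjectured it in general. We give the integrability conditions in invariant form and solve them: every integrable system is recovered from algebraic data at one point by a linear Riemann--Hilbert problem. We also compute the number of conservation laws of hydrodynamic type. Contrary to a second conjecture of the same authors, an integrable system need not be symmetrizable in Godunov's sense. It need not even be conservative.
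\end{abstract}

\section{Introduction}

This paper is concerned with quasilinear systems
\begin{equation}
u_t+A(u)u_x+B(u)u_y=0
\label{1}
\end{equation}
for a column $u$ of $m\geq 2$ unknowns. A {\it hydrodynamic reduction} is a substitution $u=u(R^1,\dots,R^n)$ which turns every solution of a commuting pair
$$
R^i_t=\lambda_i(R)R^i_y,\qquad R^i_x=\mu_i(R)R^i_y
$$
into a solution of (\ref{1}). With $\partial_i=\partial/\partial R^i$, this amounts to the equations \cite{Ts, FK1}
\begin{equation}
\frac{\partial_i\lambda_j}{\lambda_i-\lambda_j}=\frac{\partial_i\mu_j}{\mu_i-\mu_j}\quad (i\ne j),\qquad
(\lambda_i+\mu_iA+B)\,\partial_iu=0.
\label{red}
\end{equation}
We omit identity matrices and do not use the summation convention. Each pair $(\lambda_i,\mu_i)$ lies on the {\it dispersion curve}
\begin{equation}
\det(\lambda+\mu A+B)=0.
\label{disp}
\end{equation}

\noindent{\bf Definition} \cite{FK1}. {\it The system (\ref{1}) is called integrable if the equations (\ref{red}) are in involution for every $n$, so that its $n$-component reductions depend on $n$ functions of one variable.}

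\medskip

Throughout, $A$ and $B$ are holomorphic (for instance, complexifications of real analytic matrices), and the polynomial (\ref{disp}) is irreducible over $\C$ for generic $u$. All results are local, near a generic value of $u$.

For $m=2$, under the same irreducibility assumption, Ferapontov and Khusnutdinova \cite{FK2} derived the integrability conditions by computer algebra, in special coordinates, and found that the general solution depends on 15 constants. They proved that integrability is equivalent to the existence of a scalar pseudopotential and that it implies symmetrizability in Godunov's sense \cite{God}. They asked for an invariant form of the conditions. In \cite{FK3} they conjectured that both theorems hold for every $m$.

For $m>2$ the following is known. The Haantjes tensor of every matrix $(\kappa+A)^{-1}(\tilde\kappa+B)$, with $\kappa,\tilde\kappa$ constant, must vanish \cite{FK3}. This condition is sufficient within certain special classes, see e.g.\ \cite{FMS, XFP}. Large families of systems with pseudopotentials, deforming Krichever's Whitham hierarchy \cite{Kr}, were built from hypergeometric functions by Odesskii and Sokolov \cite{Od1, OS1, OS2}, and by Odesskii in all genera \cite{Od2}. For $m=2$ they contain the generic integrable system \cite{Od1}. The work closest to ours is \cite{Od3}, which describes the structure of systems that have both reductions and a pseudopotential. To our knowledge, neither property had been deduced from the other for $m>2$, and no classification was available.

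In Sect.~2 we give invariant necessary and sufficient conditions for integrability for every $m$ (Theorem 1). In Sect.~3 we prove the pseudopotential conjecture (Theorem 2). It follows that the determined systems of \cite{Od2} are integrable whenever their dispersion relation is irreducible; compare Remark 13 of that paper. We also show that the Haantjes condition alone is sufficient when $m\geq6$.

In Sect.~4 we classify all integrable systems, with no restriction on the singularities of the dispersion curve (Theorem 3). In Sect.~5 we count their conservation laws (Theorem 4). Sect.~6 applies these results to curves of genus $g$. There the 15 constants of \cite{FK2} become $5m+5-4g$, and the symmetrizability conjecture fails for $g\geq2$. All proofs are by hand.

\section{Derivation of the integrability conditions}

Let $Z$ be the hypersurface (\ref{disp}) in the space of $(\lambda,\mu,u)$. Near a generic point, $(\mu,u)$ are coordinates on $Z$. A prime denotes $\partial/\partial\mu$, and $d_u$ is the differential at fixed $\mu$. We call a function {\it rational} if it is rational in $\lambda,\mu$ with coefficients meromorphic in $u$. Columns are regarded as vector fields, and rows as 1-forms, in the variables $u$.

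Let $X$ and $\ell$ be right and left null vectors of $\lambda+\mu A+B$. Irreducibility has three consequences which we use freely.
\begin{itemize}
\item[\sf --] A rational identity in several points of the curve holds everywhere once it holds on an open set.
\item[\sf --] The matrix $\mu A+B$ has simple spectrum for generic $\mu$. So $X$ and $\ell$ are unique up to factors and can be taken rational. Each of them spans $\C^m$ as the point runs over any open piece of the curve.
\item[\sf --] $A$ and $B$ have no common nontrivial invariant subspace. In particular, $\ell$ and $\ell A$ are independent.
\end{itemize}
Put $k=(\lambda,\mu,1)$ and $\theta=(\ell A,\,-\ell,\,0)$, so that $\theta$ is a triple of 1-forms. For two points $q,p$ of the curve put
$$
S(q,p)=\frac{\ell_pX_q}{\mu_q-\mu_p},\qquad
\tau(q,p)=\lambda_q-\lambda_p-\lambda'_p(\mu_q-\mu_p).
$$
The expression $\ell_p(\lambda+\mu A+B)X_q$ vanishes when $(\lambda,\mu)$ is $p$ or $q$. Subtracting gives $\ell_pAX_q=-(\lambda_q-\lambda_p)S$. Hence, with unlabelled quantities and primes referring to $p$,
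\begin{equation}
\theta(X_q)=S\,(k-k_q),\qquad
\ell(\lambda'+A)X_q=-\tau S,\qquad
\ell'(\lambda'+A)X_q=-\tau S'.
\label{id}
\end{equation}
The third identity follows by differentiating the second, since $\tau'=-\lambda''(\mu_q-\mu)$.

The curve is not a line, so $\lambda'+A$ is generically invertible. We define the 1-form
$$
\gamma=d_u\lambda\,(\lambda'+A)^{-1}.
$$

\begin{theorem}
Suppose that the dispersion curve depends on $u$. Then (\ref{1}) is integrable if and only if
\begin{equation}
\gamma=a\,\ell+b\,\ell'
\label{C1}
\end{equation}
for some scalar functions $a,b$, and the triple of 1-forms $\omega=k\,(d\mu+\gamma)+b\,\theta$ on $Z$ satisfies
\begin{equation}
(c\cdot\omega)\wedge d(c\cdot\omega)=0\quad\mbox{for every constant }c\in\C^3.
\label{C2}
\end{equation}
If the dispersion curve does not depend on $u$, then (\ref{1}) is integrable if and only if a change of $u$ makes $A$ and $B$ constant.
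\end{theorem}

The product $b\ell$, and hence $\omega$, does not depend on the normalization of $\ell$. We prove necessity here and sufficiency in Sect.~3.

First we write out the involutivity conditions. Let $q_i=(\lambda_i,\mu_i)$ and $\partial_iu=w_iX_i$. Since $\partial_i\lambda_j=\lambda_j'\partial_i\mu_j+w_i\,d_u\lambda_j(X_i)$, the first equation in (\ref{red}) gives
\begin{equation}
\partial_i\mu_j=f_{ij}w_i,\qquad f_{ij}=f(q_i,q_j),\qquad
f(q,p)=\frac{(\mu_q-\mu_p)\,d_u\lambda_p(X_q)}{\tau(q,p)}.
\label{f}
\end{equation}
Thus $f(q,p)$ is the unique velocity of $\mu_p$ for which $k_p$ moves parallel to $k_q-k_p$ while $u$ moves along $X_q$.

Put $D_i=X_i+\sum_{j\ne i}f_{ij}\,\partial/\partial\mu_j$. The equality of the mixed derivatives of $u$ requires
\begin{equation}
D_iX_j-D_jX_i+h_{ij}X_j-h_{ji}X_i=0
\label{I1}
\end{equation}
for some scalars $h_{ij}=h(q_i,q_j)$, and it gives $\partial_iw_j=h_{ij}w_iw_j$. The equations for $u,\mu_j,w_j$ form the Gibbons--Tsarev system \cite{GT, OS2}. Its remaining compatibility conditions are
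\begin{align}
J_{ijl}&:=D_if_{jl}-D_jf_{il}+h_{ij}f_{jl}-h_{ji}f_{il}=0,\label{I2}\\
K_{ijl}&:=D_ih_{jl}-D_jh_{il}+h_{ij}h_{jl}-h_{ji}h_{il}=0.\label{I3}
\end{align}
As in \cite{FK2, OS2}, integrability means that (\ref{I1})--(\ref{I3}) hold identically in $u,q_i,q_j,q_l$.

We call a 1-form $\alpha$ {\it Frobenius} if $\alpha\wedge d\alpha=0$.

\begin{lemma}
Let $\alpha_i$ be two or three independent 1-forms, all of whose constant linear combinations are Frobenius. Then $d\alpha_i=\eta\wedge\alpha_i$ for a single 1-form $\eta$. In the case of three forms, $\eta$ is unique and closed.
\end{lemma}

\noindent{\bf Proof.} Write $d\alpha_i=\eta_i\wedge\alpha_i$. The condition for $\alpha_i+\alpha_j$ gives $\eta_i-\eta_j\in\langle\alpha_i,\alpha_j\rangle$. We may change $\eta_i$ by a multiple of $\alpha_i$, so we can arrange $\eta_1=\eta_2=\eta$. Then $\eta_3-\eta$ lies in $\langle\alpha_1,\alpha_3\rangle\cap\langle\alpha_2,\alpha_3\rangle=\langle\alpha_3\rangle$, and $\eta$ serves for $\alpha_3$ too. Differentiation gives $d\eta\wedge\alpha_i=0$. A form of degree at most two which is divisible by three independent 1-forms is zero, and this proves both last claims. $\Box$

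\medskip

\noindent{\bf Step 1: intersections with a line.} A generic fixed line $c\cdot k=0$ meets the curve at $m$ points $q_1(u),\dots,q_m(u)$. If its equation is $\lambda=\kappa\mu+\tilde\kappa$, the fields $X_i=X(q_i(u),u)$ form an eigenframe of $(\kappa+A)^{-1}(\tilde\kappa+B)$. By (\ref{id}), the forms $c\cdot\theta$ taken at $q_i(u)$ are the dual coframe, up to nonzero factors.

The point $q_j(u)$ moves along a line that contains $q_i$. Hence the derivative of $\mu_j(u)$ along $X_i$ is $f_{ij}$, and $[X_i,X_j]=D_iX_j-D_jX_i$. A generic pair of points lies on a generic line. So (\ref{I1}) says that $[X_i,X_j]\in\langle X_i,X_j\rangle$ for every generic line. Equivalently, {\it the forms $c\cdot\theta$ at the points $q_i(u)$ are Frobenius}. By Haantjes' theorem \cite{Haa}, this is the vanishing of the Haantjes tensor, in agreement with \cite{FK3}.

\medskip

\noindent{\bf Step 2: proof of (\ref{C1}).} Fix $u$ and a generic point $p$. The tangent at $p$ crosses the curve transversally at $m-2$ further smooth points $q$. Consider the matrix $(\lambda'+A)^{-1}(\lambda+\mu A+B)$ at $p$. The vectors $X_q$ are its eigenvectors, with distinct nonzero eigenvalues, while $X_p,X_p'$ span a Jordan block with eigenvalue zero. These $m$ vectors therefore form a basis.

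At each such $q$ we have $\tau(q,p)=0$ and, by transversality, $\tau(p,q)\ne0$. Take (\ref{I1}) for the pair $(\tilde q,p)$, wedge it with $X_p\wedge X_{\tilde q}$, multiply by $\tau(\tilde q,p)$ and let $\tilde q\to q$. Only the term $f(\tilde q,p)X_p'$ survives, and we get
$$
d_u\lambda_p(X_q)\;X_p'\wedge X_p\wedge X_q=0.
$$
So $d_u\lambda$ annihilates the $m-2$ vectors $X_q$. By (\ref{id}), their annihilator is spanned by the independent forms $\ell(\lambda'+A)$ and $\ell'(\lambda'+A)$. This is (\ref{C1}).

\medskip

\noindent{\bf Step 3: proof of (\ref{C2}).} From (\ref{id}), (\ref{C1}) and (\ref{f}) we obtain
$$
f(q,p)=-(\mu_q-\mu)(aS+bS'),\qquad \gamma(X_q)=(\mu_q-\mu)(aS+bS')-bS.
$$
Hence the vector $V_q=X_q+f(q,p)\,\partial/\partial\mu$, tangent to $Z$ at $p$, satisfies
$$
\omega(V_q)=-bS\,k+bS\,(k-k_q)=-bS\,k_q.
$$
For the points $q_i(u)$ of Step 1, the $m$ independent fields $V_i=V_{q_i}$ thus span the kernel of $c\cdot\omega$ on the $(m+1)$-dimensional manifold $Z$. Conditions (\ref{I1}) and (\ref{I2}), the latter with $q_l=p$, say precisely that $[V_i,V_j]=h_{ji}V_i-h_{ij}V_j$. This proves (\ref{C2}) for generic $c$, and hence for all $c$.

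\medskip

\noindent{\bf Step 4: a constant dispersion curve.} Here $f=0$. Fix a generic point $p$ and normalize $\ell$ by $\ell_pX_p=1$, so that $\theta(X_p)=-k'$. By Step 1, applied to the lines through $p$, all constant combinations of $\ell$ and $\ell A$ are Frobenius. So $d\theta=\eta_p\wedge\theta$ by Lemma 1.

Evaluate this identity on $(X_q,X_p)$ modulo the constant vector $k_q-k$. Using (\ref{id}) and (\ref{I1}) we find $\eta_p(X_q)=h(q,p)$. Now (\ref{I3}) says that $\eta_p$ is closed, say $\eta_p=d\ln\rho_p$. By (\ref{I1}) the fields $\rho_pX_p$ commute for different $p$. They span the tangent space, so they are constant in suitable coordinates. In these coordinates $\mu A+B$ has constant eigenvalues and eigenvectors, so $A$ and $B$ are constant.

This completes the proof of necessity in Theorem 1.

\section{Pseudopotentials}

Consider a pair of equations
\begin{equation}
\psi_t=F(\psi_y,u),\qquad \psi_x=G(\psi_y,u).
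\label{Lax}
\end{equation}
As in \cite{FK2}, we allow $F$ and $G$ to depend on a parameter $\zeta$. We write $\xi=\psi_y$, and the subscript $u$ denotes the gradient at fixed $\xi,\zeta$. The pair is compatible by virtue of (\ref{1}) if and only if
\begin{equation}
F_u=-G_uA,\qquad G_u(F_\xi+G_\xi A+B)=0,
\label{FG}
\end{equation}
and then $\psi_{xt}-\psi_{tx}=G_u(u_t+Au_x+Bu_y)$. We call (\ref{Lax}) a {\it pseudopotential} of (\ref{1}) if its compatibility is equivalent to (\ref{1}). This means that (\ref{FG}) holds and that the rows $G_u$ span $\C^m$ as $\xi$ and $\zeta$ vary.

\begin{theorem}
For every $m\geq2$, a system (\ref{1}) with an irreducible dispersion relation is integrable if and only if it has a pseudopotential.
\end{theorem}

We show that the conditions of Theorem 1 produce a pseudopotential, and that a pseudopotential implies (\ref{I1})--(\ref{I3}). Together with Sect.~2 this proves Theorems 1 and 2. Put $\Psi=(F,G,\xi)$.

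\medskip

\noindent{\bf Construction of the pseudopotential.} There are three cases.

{\bf Case 1:} $b\ne0$. The three components of $\omega$ are independent, because $\ell$ and $\ell A$ are. By Lemma 1, $d\omega=\eta\wedge\omega$ with $\eta$ closed, and $\eta$ is rational since it is unique. Write $\eta=-d\ln\rho$ and define $\Psi$ by $d\Psi=\rho\,\omega$. Then $d\xi=\rho(d\mu+\gamma)$, so $(\xi,u)$ are coordinates on $Z$, and
$$
dF=\lambda\,d\xi+\rho b\,\ell A,\qquad dG=\mu\,d\xi-\rho b\,\ell.
$$
These formulas give (\ref{FG}).

{\bf Case 2:} $b=0$, $a\ne0$. By (\ref{C2}) the form $d\mu+\gamma$ is Frobenius. Let $\zeta$ be a first integral of it, and take $(\zeta,u)$ as coordinates on $Z$. Then $\mu_u=-\gamma$ and $\lambda_u=\lambda'\mu_u+d_u\lambda=\gamma A$. So $F=\lambda\xi$ and $G=\mu\xi$ satisfy (\ref{FG}).

{\bf Case 3:} $A$ and $B$ are constant. Take $\zeta=\mu$, $F=\lambda\xi-\ell Au$ and $G=\mu\xi+\ell u$.

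In each case $G_u$ is a nonzero multiple of $\ell$ along an open piece of the curve, so these rows span $\C^m$.

\medskip

\noindent{\bf A pseudopotential implies integrability.} By (\ref{FG}), $p=(F_\xi,G_\xi)$ is a point of the dispersion curve with left null vector $\ell=G_u$. In this normalization
$$
\Psi_\xi=k,\qquad \Psi_u=-\theta.
$$
The point $p$ moves when $\xi,\zeta$ vary. Otherwise the matrix $F_\xi+G_\xi A+B$ would be zero and (\ref{disp}) would be reducible.

{\it Proof of (\ref{I1}).} Take a generic line $c\cdot k=0$ through a generic value of $p$, and follow this intersection point as $u$ varies.

If $p$ depends on $\xi$, fix $\zeta$ and solve $c\cdot k=0$ for $\xi=\xi(u)$. Then $d(c\cdot\Psi)=-c\cdot\theta$.

If $p$ does not depend on $\xi$, then $\ell_\xi=\kappa\ell$ for a scalar function $\kappa$, so $k_u=-\kappa\theta$. Fix $\xi$ and solve $c\cdot k=0$ for $\zeta=\zeta(u)$. This gives $(c\cdot k_\zeta)\,d\zeta=\kappa\,c\cdot\theta$. If $\kappa\ne0$, then $c\cdot\theta$ is proportional to $d\zeta$. If $\kappa\equiv0$, then $\zeta$ is constant and again $d(c\cdot\Psi)=-c\cdot\theta$.

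In every case $c\cdot\theta$ is Frobenius. This property is a rational identity in the point and the slope of the line, so it holds at all intersection points of all generic lines. Step 1 now gives (\ref{I1}).

{\it Proof of (\ref{I2}).} Put $S_i=S(q_i,p)$, and let $D_i$ act on functions of $\xi,\zeta,u$ by $D_iu=X_i$, $D_i\xi=S_i$, $D_i\zeta=0$. By (\ref{id}),
\begin{equation}
D_i\Psi=S_i\,k_i.
\label{DPsi}
\end{equation}
Differentiating in $\xi$ gives $D_ik=(S_i)_\xi\,(k_i-k)$. Hence $D_i\mu=f(q_i,p)$ for $\mu=G_\xi$.

The operator
$$
\Omega_{ij}=D_iD_j-D_jD_i+h_{ij}D_j-h_{ji}D_i
$$
is of first order. It annihilates $\zeta$, and it annihilates $u$ by (\ref{I1}). So on functions of $\xi,\zeta,u$ it is a multiple of $\partial_\xi$, and $\Omega_{ij}\Psi$ is the same multiple of $k$. On the other hand, we have
$$
D_ik_j=\sigma_{ij}(k_i-k_j),\qquad \sigma_{ij}=f_{ij}/(\mu_i-\mu_j),
$$
so (\ref{DPsi}) shows that $\Omega_{ij}\Psi\in\langle k_i,k_j\rangle$. Three generic points of the curve are not collinear, so the multiple is zero. The equation $\Omega_{ij}\mu=0$ is (\ref{I2}) with $q_l=p$.

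For later use we record the vanishing of the coefficient of $k_j$ in $\Omega_{ij}\Psi$:
\begin{equation}
D_iS_j=(\sigma_{ij}-h_{ij})S_j+\sigma_{ji}S_i.
\label{DS}
\end{equation}

{\it Proof of (\ref{I3}).} Define formal derivatives $\partial_i$ to act as $w_iD_i$ on $u,\xi,\zeta,\mu_j$, with $\partial_iw_j=h_{ij}w_iw_j$. Then
$$
[\partial_i,\partial_j]\mu_l=w_iw_jJ_{ijl},\qquad [\partial_i,\partial_j]w_l=w_iw_jw_lK_{ijl},
$$
and $[\partial_i,\partial_j]=w_iw_j\Omega_{ij}$ on functions $\Phi$ of $\xi,\zeta,u$. For any such function,
\begin{equation}
\sum_{\rm cyc}[\partial_i,\partial_j]\,\partial_l\Phi=\sum_{\rm cyc}\partial_l\,[\partial_i,\partial_j]\Phi,
\label{Jac}
\end{equation}
because both sides equal the alternating sum of the six triple derivatives. Take $\Phi=\Psi$, so that $\partial_l\Psi=w_lS_lk_l$. Since $\Omega_{ij}=0$ and $J_{ijl}=0$, we obtain $\sum_{\rm cyc}K_{ijl}S_lk_l=0$. The three vectors $k_l$ are independent and $S_l\ne0$, so $K_{ijl}=0$. $\Box$

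\medskip

{\bf Remark 1.} Relations of the type (\ref{DPsi}) and (\ref{DS}) appear in \cite{Od3}, where the compatibility of the Gibbons--Tsarev system is assumed. The link between (\ref{I2}) and the Jacobi identity, on which the next corollary rests, is noted in Remark 3.1 of that paper.

\begin{corollary}
For $m\geq6$, the system (\ref{1}) is integrable if and only if the Haantjes tensor of $(\kappa+A)^{-1}(\tilde\kappa+B)$ vanishes for all constants $\kappa,\tilde\kappa$.
\end{corollary}

\noindent{\bf Proof.} By Step 1 the condition is equivalent to (\ref{I1}). Given (\ref{I1}), the identity (\ref{Jac}) with $\Phi=u$ reads
$$
\sum_{\rm cyc}(K_{ijl}X_l+J_{ijl}X_l')=0.
$$
The vectors $X$ span $\C^m$, so $X,X',\dots,X^{(5)}$ are independent at a generic point. Letting three points approach this one, we see that the six vectors $X_l,X'_l$ are generically independent. Hence $J_{ijl}=K_{ijl}=0$. $\Box$

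\medskip

{\bf Remark 2.} The equations (\ref{FG}) say that $\Psi_\xi\times\Psi_u=-G_u\,(1,A,B)$. In other words, this vector product is a linear combination of the equations (\ref{1}). That property survives any reparametrization of the curve $\xi\mapsto\Psi$. So under linear changes of $t,x,y$ the triple $\Psi$ simply transforms as a covector.

Differentiating the first equation (\ref{FG}) in $\xi$ gives $\gamma=-G_{u\xi}$. Hence in Cases 1 and 2, with $\ell=G_u$,
\begin{equation}
\ell_\xi=\mu_u=-\gamma,\qquad \mu_\xi=-b.
\label{norm}
\end{equation}

\section{Classification}

Consider constant matrices $A={\rm diag}(v_1,\dots,v_m)$ and $B$, with distinct $v_i$ and an irreducible curve (\ref{disp}). Near $\mu=\infty$ the curve has $m$ sheets. The $i$th sheet contains the point at infinity $o_i$ where $\lambda/\mu=-v_i$.

We call a rational function $\varphi$ on the curve a {\it multiplier} if $\varphi\,\ell=\ell M(\mu)$ for a matrix polynomial $M$. The multipliers form a ring which contains $\lambda$ and $\mu$. Let $\gamma=a\ell+b\ell'$ with rational $a,b$. We call the triple $(A,B,\gamma)$ {\it admissible} if it has the following two properties.
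\begin{itemize}
\item[(i)] Normalize $\ell$ to have a simple pole at $o_i$. Then $a=O(\mu)$ and $b=O(\mu^3)$ at $o_i$. Moreover, either $b$ has a pole of order exactly 3 at every $o_i$ (Case 1), or $b\equiv0$ and $a$ has a pole at every $o_i$ (Case 2).
\item[(ii)] All components of $\gamma$ and of $b\ell$ are multipliers.
\end{itemize}
Apart from the requirement of exact pole orders, these conditions are linear in $\gamma$.

\begin{theorem}
Every admissible triple is the value at $u=0$ of $(A,B,\gamma)$ for an integrable system, given by the linear problem (\ref{RH}) below.

Conversely, take any integrable system whose dispersion curve depends on $u$. After a generic linear change of $t,x,y$ and a change of $u$, the value of $(A,B,\gamma)$ at a generic point is admissible, and the system coincides with the one constructed from this triple.
\end{theorem}

In particular, such a system is determined, up to a change of $u$, by $A$, $B$ and their first derivatives at one generic point.

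\medskip

\noindent{\bf The construction in Case 1.} Since $a/b=O(\mu^{-2})$, we can rescale $\ell$ near each $o_i$ so that $a=0$, keeping its simple pole. Define functions $\xi,F^0,G^0$ which vanish at $o_i$ by
$$
d\xi=-d\mu/b,\qquad dF^0=\lambda\,d\xi,\qquad dG^0=\mu\,d\xi.
$$
They are holomorphic at $o_i$, the function $z=\sqrt\xi$ is a local coordinate, and $G^0_z\ne0$.

We regard a function on the $m$ sheets as an $m$-tuple of Laurent series in $z$. Put
$$
\W=\{\ell\,Y(\mu):\ Y\mbox{ a polynomial column}\}.
$$
Multipliers preserve $\W$. By (ii), the derivative $(\ell Y)_\xi=-\gamma Y-b\ell Y'$ of any element of $\W$ is a multiplier.

Let $\Lambda(\mu)$ be the matrix whose $i$th row is $\ell$ on the $i$th sheet, so that $\W=\{\Lambda Y\}$. The matrix $\Lambda/\mu$ is holomorphic and invertible on some region $R_0\leq|\mu|\leq\infty$, and it is diagonal at infinity. Hence {\it an element of $\W$ without poles is zero}. We take $R_0$ so large that $z$ is a coordinate on each sheet over this region.

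Let $\HH$ be the Banach space of $m$-tuples of Laurent series that converge absolutely on $|z|=\varepsilon$. Split it as $\HH_+\oplus\HH_-$ into nonnegative and negative powers of $z$. Choose $\varepsilon$ so small that $|z|\leq2\varepsilon$ implies $|\mu|\geq2R_0$. For $\phi\in\HH_-$ put
$$
T\phi=-\Lambda\,[\Lambda^{-1}\phi]_{<0},
$$
where $[\ ]_{<0}$ keeps the negative powers of $\mu$ in the Laurent expansion on $|\mu|=R_0$. By Cauchy's estimates, $T:\HH_-\to\HH_+$ is bounded. If $\phi$ has finitely many terms, then $\phi+T\phi=\Lambda[\Lambda^{-1}\phi]_{\geq0}$ lies in $\W$. So $\pi(\phi_++\phi_-)=\phi_+-T\phi_-$ is a bounded projection onto $\HH_+$, and every element of its kernel with a finite polar part lies in $\W$.

For small $r=(r_1,\dots,r_m)$ put $s=z\sqrt{1-r_i/z^2}$ on the $i$th sheet, so that $s^2=\xi-r_i$. Define $\JJ(r):\HH_+\to\HH$ on each sheet by
$$
\phi_0(z^2)+z\,\phi_1(z^2)\ \longmapsto\ \phi_0(z^2)+s\,\phi_1(z^2).
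$$
This operator depends holomorphically on $r$, and $\pi\JJ(0)$ is the identity. We can therefore set
\begin{equation}
F=\JJ(r)\,(\pi\JJ(r))^{-1}F^0,\qquad G=\JJ(r)\,(\pi\JJ(r))^{-1}G^0.
\label{RH}
\end{equation}
Write $\W[[r]]$ for the functions whose Taylor coefficients in $r$, at fixed $z$, lie in $\W$. Since $\pi(F-F^0)=\pi(G-G^0)=0$, we have:
\begin{equation}
F,G\mbox{ are holomorphic in }(s,r),\qquad F-F^0,\ G-G^0\in\W[[r]].
\label{prop}
\end{equation}
An element of $\W[[r]]$ which is holomorphic in $(s,r)$ is zero, because its Taylor coefficients of lowest order have no poles. Hence (\ref{prop}) determines $F$ and $G$ uniquely.

The derivative $G_j=\partial G/\partial r_j$ lies in $\W[[r]]$. It has a simple pole at $s=0$ on the $j$th sheet and no other poles. So any element of $\W[[r]]$ with at most simple poles at $s=0$ is a combination of the $G_j$ with coefficients holomorphic in $r$. We apply this twice.

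First, $F_j=-v_j(r)G_j$, where $v_j(r)=-F_s/G_s$ at $s=0$ on the $j$th sheet. Second, $(F_\xi+v_jG_\xi)G_j$ lies in $\W[[r]]$, because the Taylor coefficients of $F_\xi$ and $G_\xi$ are multipliers. Its poles are at most simple, since the first factor is regular on the $j$th sheet and the second is regular on the others. Therefore
$$
(F_\xi+v_jG_\xi)\,G_j=-\sum_iG_iB_{ij}(r).
$$
These are the equations (\ref{FG}) for $A={\rm diag}(v_j(r))$ and $B=(B_{ij}(r))$.

At $r=0$, each $G_j$ is a nonzero constant multiple of the component $\ell_j$. Rescaling the $r_j$, we get coordinates $u$ in which $G_u=\ell$ at the origin. Then $A$, $B$ and $\gamma=-G_{u\xi}$ take the prescribed values there. The dispersion curve stays irreducible for small $r$, so the system is integrable by Theorem 2.

\medskip

\noindent{\bf The construction in Case 2.} Take $z=1/\mu$ on the initial curve, and put $\W=\{\gamma\,Y(\mu)\}$. By (ii), this space consists of multipliers. Define $\Lambda$, $T$ and $\pi$ as before, using the row $z\gamma$, which has simple poles. Put $s=z-r_i$, and let $\JJ(r)$ be multiplication by $z/s$.

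Applying (\ref{RH}) to $z\lambda$ and $z\mu$ and then dividing by $z$, we obtain functions $\lambda(z,r)$ and $\mu(z,r)$. They have at most simple poles at $s=0$ and differ from their initial values by elements of $\W[[r]]$. These two properties determine them, because an element of $\W[[r]]$ with at most simple poles now vanishes.

The derivative $\partial\mu/\partial r_j$ has a double pole on the $j$th sheet only. So these derivatives span the elements of $\W[[r]]$ with at most double poles. As before, $\partial\lambda/\partial r_j=-v_j\,\partial\mu/\partial r_j$, and $(\lambda+v_j\mu)\,\partial\mu/\partial r_j$ is a combination of the $\partial\mu/\partial r_i$. Thus $F=\lambda\xi$, $G=\mu\xi$ is a pseudopotential with parameter $\zeta=z$. The initial values are checked as in Case 1.

\medskip

\noindent{\bf Necessity of (i).} Take an integrable system in Case 1 and a generic line $c\cdot k=0$. Construct $\Psi$ as in Sect.~3 near each of the $m$ intersection points. By Remark 2 we may change $t,x,y$ so that this line goes to infinity.

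The new $\xi$ is $c\cdot\Psi$. It has a nondegenerate critical point at $o_i$. Let $r_i(u)$ be the critical value, normalized to vanish at the base point. Then $dr_i$ is a nonzero multiple of $c\cdot\theta$ at $o_i$. By Step 1, the $r_i$ are coordinates in which the new $A$ is diagonal.

The new $F,G$ are holomorphic in $r$ and $s=\sqrt{\xi-r_i}$. At $s=0$ the vector $\Psi_s$ is a nonzero multiple of $(-v_i,1,0)$, so $G_s\ne0$. Hence $\ell=G_u$ and $\mu=G_\xi$ have simple poles, $a=0$, and $b=-\mu_\xi$ has a pole of order 3.

In Case 2, let $r_i(u)$ be the value of $\zeta$ at $o_i$. Again $dr_i$ is a nonzero multiple of $c\cdot\theta$. The new $\mu$ has a simple pole at $\zeta=r_i$, so $\gamma=-\mu_u$ has a double pole. This proves (i). In this case we choose $\zeta$ to equal $1/\mu$ over the base point.

\medskip

\noindent{\bf Necessity of (ii).} Put $\ell=G_u$. By Sect.~3, it is a rational row times a scalar whose logarithmic derivatives in $u$ are rational. The components of a rational left null vector form a basis of the function field of the curve over $\C(\mu)$, because $\Lambda$ is invertible. Hence there are unique matrices $M^0(e),M^1(e),M^2(e)$, rational in $\mu$ and linear in a vector $e\in\C^m$, such that
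$$
\partial_e\ell=\ell M^0(e),\qquad (\gamma e)\,\ell=\ell M^1(e),\qquad (b\ell e)\,\ell=\ell M^2(e).
$$
Here $\partial_e$ is the derivative along $e$ at fixed $\xi,\zeta$.

By (\ref{norm}),
$$
D_i\ell=\ell M^0(X_i)-S_i\gamma,\qquad D_i\mu=-\gamma X_i-bS_i.
$$
Substitute $S_j=\ell X_j/(\mu_j-\mu)$ into (\ref{DS}), multiply by $\mu_j-\mu$ and cancel $\ell$. We find that
$$
M^0(X_i)X_j-\frac{M^1(X_j)X_i}{\mu_i-\mu}-\frac{M^1(X_i)X_j}{\mu_j-\mu}
-\frac{M^2(X_i)X_j}{(\mu_i-\mu)(\mu_j-\mu)}
$$
has no finite poles in $\mu$ other than $\mu_i$ and $\mu_j$.

For fixed generic $\mu_i,\mu_j$, each of $X_i$ and $X_j$ runs over a basis. By bilinearity we may replace them by arbitrary fixed vectors. Now give each of $\mu_i,\mu_j$ two generic values. At any prescribed finite $\mu$, the resulting $4\times4$ matrix of coefficients of the four numerators is invertible, being a tensor product of two invertible $2\times2$ matrices. So $M^0,M^1,M^2$ have no finite poles, and they are polynomials. This proves (ii).

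\medskip

\noindent{\bf Uniqueness.} For a column $Y(\mu,u)$ polynomial in $\mu$ we have
$$
\partial_e(\ell Y)=\ell\,\bigl(M^0(e)Y-M^1(e)Y'+d_uY(e)\bigr),
$$
and the new column is again polynomial. The components of $G_u$ and $F_u$ have the form $\ell Y$. Hence so do all higher derivatives of $F$ and $G$ in $u$, with the same $Y$ on every sheet.

After a change $\Psi\to{\rm const}\cdot\Psi+{\rm const}$ on each sheet, the pseudopotential of the given system therefore satisfies (\ref{prop}), or its analogue in Case 2. So it coincides with the one constructed above. Since a pseudopotential determines $A$ and $B$, Theorem 3 is proved. $\Box$

\section{Conservation laws}

A function $U(u)$ is the density of a conservation law of hydrodynamic type if and only if
\begin{equation}
d(dU\,A)=0,\qquad d(dU\,B)=0.
\label{cl}
\end{equation}
Let $N$ be the dimension of the space of solutions modulo constants.

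\begin{theorem}
For the integrable system with admissible triple $(A,B,\gamma)$,
$$
N=2m-\dim\,\langle\gamma_i\ell_j+\gamma_j\ell_i:\ i\ne j\rangle ,
$$
where the indices label components and the span is taken among functions on the curve. Consequently $N=2m-\dim Q+\delta$, where $Q=\langle\ell_i\ell_j:\ i\ne j\rangle$ and $\delta\in\{0,1\}$. One always has $N\leq m+1$, with equality exactly when the system is symmetrizable in Godunov's sense.
\end{theorem}

Symmetrizable means here that $m$ conserved densities can serve as coordinates, and that a further one has a nondegenerate Hessian in them.

\medskip

\noindent{\bf Proof.} We use the coordinates $r$ of Sect.~4 and take $\ell=G_r$ at $r=0$. In Case 2 we multiply $\W$ by $\xi$, so that $\W=\{\ell Y(\mu)\}$ in both cases. By (\ref{norm}), $\partial_\xi(\ell_i\ell_j)=-\gamma_i\ell_j-\gamma_j\ell_i$. So we must prove that $N=2m-\dim\partial_\xi Q$. The second formula then follows, because an element of $Q$ is determined by its restriction to one sheet, so the kernel of $\partial_\xi$ on $Q$ has dimension $\delta\leq1$.

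{\it The system (\ref{cl}) is of finite type.} Differentiate (\ref{cl}) once. The first equation expresses all third derivatives of $U$ except $U_{iii}$ through lower ones. The second then expresses $B_{ij}U_{iii}$ for $j\ne i$. By irreducibility, every row of $B$ has a nonzero off-diagonal entry. So all third derivatives are linear combinations of lower ones, with holomorphic coefficients. By integration along rays, a solution is determined by its 2-jet, every formal solution converges, and $N$ is the same at all points near the origin.

{\it The bound $N\leq m+1$.} If $dU=0$ at the origin, the Hessian $H$ of $U$ there makes $HA$ and $HB$ symmetric. The kernel of $H$ is then invariant under $A$ and $B$, so $H$ is zero or invertible. Such matrices form a space of dimension at most one. This proves the last sentence of the theorem.

{\it Products.} Let $\W^2$ be the span of products of two elements of $\W$. Then $\partial_\xi\W^2\subset\W$, since $\xi$-derivatives of elements of $\W$ are multipliers. The equation $\ell(\lambda+\mu A+B)=0$ gives
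$$
(v_i-v_j)\,\mu\,\ell_i\ell_j=\ell_i(\ell B)_j-\ell_j(\ell B)_i.
$$
By induction on the power of $\mu$,
\begin{equation}
\W^2=Q+\sum_i\C[\mu]\,\ell_i^2.
\label{W2}
\end{equation}
In both cases the elements of $\partial_\xi Q$ have poles of order at most 3 in $z$. The element $\partial_\xi(\mu^n\ell_i^2)$ has a pole of order $n+4$ on the $i$th sheet and of order at most $n+2$ on the others. So an element of $\partial_\xi\W^2$ with poles of order at most 3 lies in $\partial_\xi Q$.

Let $\mathcal V\subset\W$ be spanned by the derivatives $G_i,G_{ii}$ at $r=0$. Their poles show that $\dim\mathcal V=2m$, and these poles have order at most 3. The equation $d(G_rA)=0$ expresses $G_{ij}$, $i\ne j$, through $G_i$ and $G_j$. Further, $G_rB=G_\xi F_r-F_\xi G_r$ by (\ref{FG}), whence
\begin{equation}
d(G_rB)=\partial_\xi(G_r\wedge F_r)=\sum_{i<j}(v_i-v_j)\,\partial_\xi(G_iG_j)\,dr_i\wedge dr_j.
\label{dGB}
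\end{equation}
At $r=0$ the left side has coefficients in $\mathcal V$. Therefore $\mathcal V\cap\partial_\xi\W^2=\partial_\xi Q$.

{\it Upper bound.} A solution $U$ of (\ref{cl}) defines a linear functional $\nu$ on $\mathcal V$ by $\nu(G_i)=U_i(0)$ and $\nu(G_{ii})=U_{ii}(0)$. Both $U$ and $G$ satisfy the first equation (\ref{cl}), so $\nu(G_{ij})=U_{ij}(0)$ as well. By the second equation and (\ref{dGB}), $\nu$ vanishes on $\partial_\xi Q$. Since $\nu$ determines $U$ up to a constant, $N\leq2m-\dim\partial_\xi Q$.

{\it Lower bound.} Any functional $\nu$ on $\mathcal V$ that vanishes on $\partial_\xi Q$ extends to a functional on $\W$ that vanishes on $\partial_\xi\W^2$. Apply it to Taylor coefficients and put $U=\nu(G-G|_{r=0})$. Then $dU\,A=-d\,\nu(F-F|_{r=0})$ is closed, and $dU\,B$ is closed by (\ref{dGB}). So $U$ is a formal, and hence convergent, solution of (\ref{cl}) which induces the given $\nu$. $\Box$

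\section{Examples}

{\bf Example 1.} To illustrate Theorem 1, take the dispersionless KP system in the form
$$
v_t=w_y,\qquad w_t=v_x-vv_y.
$$
Its dispersion curve is $\mu=\lambda^2+v$, and $\ell=\lambda\,dv+dw$. One finds $\gamma=-dv$, so $a=0$ and $b=-2\lambda$. Then
$$
\omega=2\lambda\;d\Bigl(\frac{\lambda^2}{2}+v,\ \ \frac{\lambda^3}{3}+v\lambda+w,\ \ \lambda\Bigr).
$$
So (\ref{C2}) holds, and we recover the familiar pseudopotential with $\xi=\lambda$.

\medskip

\noindent{\bf Example 2.} We use the classical correspondence between matrix pencils and line bundles \cite{Bea}. Let $\Gamma$ be a compact Riemann surface of genus $g$, and let $O=o_1+\dots+o_m$ be a divisor of distinct points. Let $\lambda,\mu$ be sections of $\mathcal O(O)$ such that $\mu$ has a pole at every $o_i$ and the values $v_i=-(\lambda/\mu)(o_i)$ are distinct. Let $E$ be a line bundle of degree $g-1$ without holomorphic sections.

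By the Riemann--Roch theorem, sections of $E$ with poles only on $O$ correspond bijectively to their polar parts. Let $\ell_i$ be a section whose only pole is a simple pole at $o_i$. Then $(\lambda+v_j\mu)\ell_j=-\sum_i\ell_iB_{ij}$ defines a matrix $B$. The polynomial (\ref{disp}) is irreducible, because $\lambda$ separates the $m$ sheets of $\mu$.

Here $\W$ consists of all sections of $E$ that are regular off $O$, and the multipliers are all functions regular off $O$. So admissible forms $\gamma$ are exactly $\gamma=L\ell$, where
$$
L:E\to\mathcal O(O)
$$
is a holomorphic differential operator of order one or zero whose leading coefficient does not vanish on $O$. The first-order symbols are sections of a line bundle of degree $m-3g+3$. The operators of order zero are sections of a line bundle of degree $m-g+1$.

Let $m\geq5g-2$. Then $O$ is very ample, and both bundles are nonspecial and free of base points. So admissible triples exist, and the operators $L$ form a space of dimension $2m-6g+6$. Adding the parameters of $(\Gamma,O)$, of $\lambda,\mu$ and of $E$, we obtain
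$$
(2m-6g+6)+(3g-3+m)+2(m-g+1)+g=5m+5-4g
$$
constants. The choice of the base point and a common scaling of $u$ are not factored out. For $m=2$, $g=0$ this is the number 15 of \cite{FK2}. Systems of genus $g$ with $m-3g+3$ punctures were constructed by hypergeometric integrals in \cite{Od2}; the role of the punctures is played here by the zeros of the symbol of $L$.

The space $\W^2$ consists of all sections of $E^2$ regular off $O$. By (\ref{W2}), those with at most simple poles form $Q$. Hence $\dim Q=h^0(E^2(O))=m+g-1$, and Theorem 4 gives the following.

\begin{corollary}
The integrable systems of Example 2 have $N=m+1-g+\delta$ conservation laws of hydrodynamic type, where $\delta\in\{0,1\}$. For $g=0$ they are symmetrizable in Godunov's sense. For $g\geq2$ they are not. For $g\geq3$ they have fewer than $m$ conservation laws, so they have no conservative form.
\end{corollary}

For instance, there are non-symmetrizable integrable systems with $m=8$ and non-conservative ones with $m=13$. For the conservation laws of the hypergeometric systems of genus zero, see also \cite{OS1}.

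\medskip

\noindent{\bf Example 3.} Suppose that the projective dispersion curve is smooth. Then every admissible triple comes from Example 2. Indeed, take for $\Gamma$ the curve itself. Take for $E$ the bundle generated off $O$ by the components of $\ell$, extended over $O$ so that $\ell$ has simple poles. Functions regular off $O$ are polynomials in $\lambda,\mu$, so the sections of $E$ regular off $O$ form $\W$. They correspond bijectively to their polar parts, so $h^0(E)=h^1(E)=0$.

In Case 1 the symbol of $L$ is nonzero, which forces $m\geq3g-3$. In Case 2 we have $E=\mathcal O(O-D)$ with $D$ effective of degree $m-g+1$. No combination of $1,\lambda,\mu$ is a section of $E$, so $m-g+1\geq3$. For $g=(m-1)(m-2)/2$, each of these inequalities implies $m\leq3$. With Theorems 1 and 3 this gives:

\begin{corollary}
An integrable system with $m\geq4$ components and a smooth projective dispersion curve has constant coefficients in suitable variables $u$.
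\end{corollary}

\noindent{\bf Example 4.} For $g=0$ the data are explicit. Let $p$ be a coordinate on $\Gamma$, and put $\Delta=\prod_i(p-o_i)$. Then
$$
\ell_i=\frac{1}{p-o_i},\qquad L=\frac{P\,\partial_p+\tilde P}{\Delta}.
$$
Here $P$ and $\tilde P$ are polynomials of degrees at most $m+3$ and $m+2$, with equal coefficients in these degrees. If $P\ne0$, the pseudopotential over the base point is
$$
\Psi=-\int(\lambda,\mu,1)\,\frac{\rho\,\Delta}{P}\,dp,\qquad \rho=\exp\int\frac{\tilde P}{P}\,dp.
$$
Simple roots of $P$ give the hypergeometric integrals of \cite{Od1}, multiple roots give their confluent forms, and $P=0$ is Case 2. An irreducible conic is smooth. So for $m=2$ this list, together with the linear systems, contains every integrable system, including all degenerate ones.

\section{Conclusion}

For $(2+1)$-dimensional systems of hydrodynamic type with any number of components and an irreducible dispersion relation, we have shown that
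\begin{itemize}
\item[\sf --] integrability is equivalent to the existence of a scalar pseudopotential, and it is expressed by the invariant conditions of Theorem 1;
\item[\sf --] every integrable system is linear or is obtained from an admissible triple by a linear Riemann--Hilbert problem;
\item[\sf --] the triple determines the number of conservation laws, and Godunov symmetrizability can fail.
\end{itemize}

Two questions remain open. We do not know whether the Haantjes condition is sufficient for $m=3,4,5$. Our arguments also do not cover reducible dispersion relations, for which that condition is known to be insufficient \cite{FK3}.

\end{document}
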